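# Siegel modularity of the all-genus Gromov–Witten partition function of the Schoen threefold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in every degree over $\mathbb P^1$ the all-genus partition function of Schoen's Calabi–Yau threefold is a meromorphic Siegel modular form, and we locate its poles. The proof combines the holomorphic anomaly equation with wall-crossing for sheaves of arbitrary rank.

**Contents.** 0. Introduction. 1. The partition function and the Mukai lattice. 2. Proof of Theorem 1. 3. Proof of Theorems 2 and 3. 4. Proof of a key property. Appendix: List of symbols.

## 0. Introduction

This paper concerns the sum over all genera of the Gromov–Witten (GW) potentials of a compact Calabi–Yau threefold of holonomy $SU(3)$. For Schoen's threefold we prove that this sum, in any fixed degree $k$ over $\mathbb P^1$, is a meromorphic Siegel modular form of paramodular level $k$. The poles of these forms give the growth of the BPS indices and show that the full partition function diverges.

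Structure theorems for such threefolds have mostly been proved one genus at a time. Chang, Guo and Li [CGL] placed each potential $F_g$ of the quintic in a fixed ring with five generators, and deduced that it converges. Oberdieck and Pixton [OP2] proved that the potentials of the Schoen threefold are quasi-Jacobi forms. They found the Igusa cusp form in the genus sum for $k=1$, and left open how Siegel modular forms enter for $k>1$. Theorem 1 answers this question.

Let $R_1,R_2\to\mathbb P^1$ be rational elliptic surfaces, each with twelve nodal fibers, lying over disjoint sets of points. The Schoen threefold [Sc] is
$$X=R_1\times_{\mathbb P^1}R_2 .$$
It is simply connected and has Euler number $0$. Let $D$ be the class of a fiber of $X\to\mathbb P^1$, let $\sigma_i$ be the zero section of $R_i$, and put $W_i=\sigma_i+D/2$. The orthogonal complement $E_i\subset H^2(R_i,\mathbb Z)$ of $\sigma_i$ and $D$ is an $E_8$ lattice. We write $(\cdot|\cdot)$ for its positive definite form. The elliptic fibrations $\pi_1:X\to R_2$ and $\pi_2:X\to R_1$ have fiber classes $f_1=DW_2$ and $f_2=DW_1$.

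A curve class has the form
$$\beta=kW_1W_2+(W_1\cdot\beta)f_1+(W_2\cdot\beta)f_2+\gamma_1W_2+\gamma_2W_1,\qquad k=D\cdot\beta,\quad \gamma_i\in E_i .$$
For $k>0$ we set
$$d_i=W_i\cdot\beta-\tfrac12-|\gamma_i|^2/2k .$$

*Convention.* We write $\mathbf e(x)=e^{2\pi ix}$, $q_i=\mathbf e(\tau_i)$ and $\zeta=\mathbf e(z)$. The imaginary parts of $\tau_1,\tau_2,z$ are $y_1,y_2,y_3$. The string coupling is $2\pi z$.

Put $Q^\beta=q_1^{W_1\cdot\beta}q_2^{W_2\cdot\beta}\mathbf e\big((\gamma_1|\mathbf z_1)+(\gamma_2|\mathbf z_2)\big)$ with $\mathbf z_i\in E_i\otimes\mathbb C$. The partition function is
$$Z=\sum_{k\ge0}Z_kt^k=(q_1q_2)^{-1/2}\exp\Big(\sum_{g\geq0,\ \beta\ne0}N_{g,\beta}(2\pi z)^{2g-2}\,t^{D\cdot\beta}Q^\beta\Big).$$
Translation by sections changes $\gamma_i$ by any element of $kE_i$ and fixes $d_1,d_2$. So for $k\geq1$
$$Z_k=\sum_{\mu=(\mu_1,\mu_2)\in(E_8/kE_8)^2}\Theta_{k,\mu_1}(\tau_1,\mathbf z_1)\,\Theta_{k,\mu_2}(\tau_2,\mathbf z_2)\,h^{(k)}_\mu(\tau_1,\tau_2,z),$$
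where $\Theta_{k,\mu}=\sum_{\gamma\equiv\mu}q^{|\gamma|^2/2k}\mathbf e((\gamma|\mathbf z))$. The vector $h^{(k)}$ is a series in $q_1,q_2$ whose coefficients are rational functions of $\zeta$.

The paramodular group $K(k)$ acts on the Siegel space
$$\mathfrak h_k=\{y_1>0,\ y_1y_2>ky_3^2\}$$
through the period matrix $\left(\begin{smallmatrix}\tau_1&z\\ z&\tau_2/k\end{smallmatrix}\right)$. It acts on $\mathbb C[(E_8/kE_8)^2]$ by a representation $\rho$ with finite image, described in §1.2.

**Definition 0.1.** For integers $m_0,\dots,m_3,b$, the Humbert surface
$$m_3(kz^2-\tau_1\tau_2)+m_1\tau_1+m_2\tau_2+bz+m_0=0$$
has discriminant $\mathfrak d=b^2-4k(m_1m_2+m_0m_3)$. It is *admissible* if $0<\mathfrak d\le\|b\|^2$, where $\|b\|\le k$ is the distance from $b$ to $2k\mathbb Z$.

**Theorem 1 (Siegel modularity).** *For every $k\ge1$, the series $h^{(k)}$ converges for $|y_3|<1$ and $y_1,y_2\gg0$, away from finitely many values of $\zeta$. It extends to a meromorphic modular form on $\mathfrak h_k$ of weight $-10$ and type $\rho$ for $K(k)$. All its poles lie on admissible Humbert surfaces.*

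The pole orders are bounded by the wall-crossing formulas of §4, so $h^{(k)}$ lies in a finite-dimensional space. Hence the GW invariants of all genera and all classes with $D\cdot\beta\le k$ are determined by finitely many of them. Since the weight is negative, $h^{(k)}$ is also determined by its polar parts.

Let $n_{g,\beta}$ be the Gopakumar–Vafa invariants. Katz, Klemm and Vafa [KKV] predicted that the index
$$\Omega(\beta,j)=\sum_g\binom{2g+2}{g+1+j}n_{g,\beta}$$
grows with the entropy of a five-dimensional black hole of charge $\beta$ and spin $j/2$.

**Theorem 2 (Black hole entropy).** *Fix $k\geq1$ and $C>1$. There is $\varepsilon>0$ such that, for $D\cdot\beta=k$, $C^{-1}\le d_1/d_2\le C$, $|j|\le\varepsilon\sqrt{d_1d_2}$ and $d_1\to\infty$,*
$$\log|\Omega(\beta,j)|=2\pi\sqrt{k\,d_1d_2-j^2/4}+O(1).$$

If $\beta=\omega^2/2$, then $(\omega^3/6)^2=k(d_1+\frac12)(d_2+\frac12)$. So the right side is the Bekenstein–Hawking entropy of [BMPV]. For one-parameter threefolds the prediction has been tested numerically in [HKMT, AKP].

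**Theorem 3 (Divergence).** *Let $z$ be real and irrational. Then the series $Z$ does not converge absolutely for any $t\neq0$ and any $\tau_i,\mathbf z_i$.*

**Remark 0.2.** The estimate in Theorem 2 is not uniform in $k$, so we do not reach the limit $\beta\mapsto N\beta$, $N\to\infty$. We do not prove that every admissible surface is a pole. The method needs the fibrations of $X$ and does not apply to the quintic.

The proof of Theorem 1 has three ingredients.

1. The modular law in $\tau_1$ and $\tau_2$, as a formal series in $z$, is proved in [OP2].
2. We show that derived equivalences preserve the counts of sheaves of every rank, up to terms supported on admissible Humbert surfaces. This is the key property, Proposition 1.5. It gives $h^{(k)}$ a hidden $\Gamma_0(k)$-symmetry. For $k>4$ this group is larger than the one generated by the two elliptic transformations.
3. After the poles are cleared, the symmetry confines the Fourier expansion to the positive cone. The convergence theorem of Aoki, Ibukiyama and Poor [AIP], in the line of [BR], then applies.

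Several ideas come from earlier work. The elliptic transformation was conjectured by Huang, Katz and Klemm [HKK] and proved for reduced base classes by Oberdieck and Shen [OS]. The Igusa formula for $K3\times E$ [OP1] also combines it with the anomaly equation. Section 4.3 adapts [Br, To, OS]. Viewing wall-crossing as re-expansion of a rational function follows [BCR] and, for Harder–Narasimhan sums, [Za]. For $1/\chi_{10}$, the relation of poles to walls is due to [Se, CV], and the relation of the highest pole to entropy is due to [DVV].

In §1 we recall the known inputs and state the key property. In §2 we deduce Theorem 1. In §3 we find the highest pole and prove Theorems 2 and 3. The key property is proved in §4, independently of §§2–3.

## 1. The partition function and the Mukai lattice

### 1.1. Known results

**(A) Stable pairs.** The threefold $X$ is a complete intersection in $\mathbb P^2\times\mathbb P^2\times\mathbb P^1$, so the GW/pairs correspondence holds [PP]. Thus the coefficient of $Q^\beta$ in the exponential above is a rational function of $\zeta$, with expansion $\sum_j(-1)^jP_{j,\beta}\zeta^j$ at $\zeta=0$. As the Euler number vanishes, $P_{j,\beta}$ is also the Donaldson–Thomas invariant of ideal sheaves [Br]. For $T=(d_1,d_2,j)$ put $\mathbf q^T=q_1^{d_1}q_2^{d_2}\zeta^j$. Then
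$$h^{(k)}_\mu=\sum(-1)^jP_{j,\beta}\,\mathbf q^T,$$
summed over $j$ and the classes $\beta$ of degree $k$ with $(\gamma_1,\gamma_2)$ a fixed lift of $\mu$.

We have $kd_i\in\mathbb Z$. We may choose $|\gamma_i|\le k$, and $\sigma_i+D$ is nef, so $d_i\ge-k-1$. Fiberwise inversion gives $h_{-\mu}=h_\mu$. For each $\beta$ only finitely many $n_{g,\beta}$ are nonzero [DIW].

**(B) Formal modularity.** We use [OP2, §0.2, Theorem 1 and Corollary 1]. First,
$$Z_0=\eta(\tau_1)^{-12}\eta(\tau_2)^{-12}.$$
Second, the genus zero potential of degree one is $\Theta_{1,0}(\tau_1,\mathbf z_1)\Theta_{1,0}(\tau_2,\mathbf z_2)Z_0$.

Third, take the coefficient of $Z_k$ at a fixed class in $H_2(R_2)$. It is a Laurent series in $z$ with coefficients holomorphic in $(\tau_1,\mathbf z_1)$. It obeys the modular law of weight $-6$, index $kd_2$ in $z$, and index $k$ in $\mathbf z_1$. Its character is $\mathrm{sgn}^{k+1}$, where $\mathrm{sgn}$ is the character of $\eta^{12}$.

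Let $\rho_k$ be $\mathrm{sgn}^{k+1}$ times the dual of the Weil representation on the $\Theta_{k,\mu}$. It factors through $SL_2(\mathbb Z/k)$. Write $h^{(k)}=\sum\phi_{d_2}(\tau_1,z)q_2^{d_2}$. Since $\Theta_{k,\mu}$ has weight $4$, the third statement says that
$$\phi_{d_2}\Big(\frac{a\tau_1+b}{c\tau_1+d},\frac z{c\tau_1+d}\Big)=(c\tau_1+d)^{-10}\,\mathbf e\Big(\frac{kd_2\,cz^2}{c\tau_1+d}\Big)\Big(\rho_k\big(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\big)\otimes1\Big)\phi_{d_2}(\tau_1,z)\tag{1.1}$$
as Laurent series in $z$. The same holds with the indices $1,2$ exchanged.

**(C) Automatic convergence** [AIP, Theorem 1.1]. Let $\Phi=\sum_{m\ge0}\phi_m(\tau_1,z)q_2^m$ be a formal series with $\phi_m$ a holomorphic Jacobi form of weight $w$ and index $km$. If $\Phi$ is symmetric or antisymmetric in $q_1,q_2$, then it is the expansion of a holomorphic modular form of weight $w$ for $K(k)$.

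### 1.2. The paramodular group

The group $K(k)\subset Sp_4(\mathbb Q)$ is the stabilizer of $\mathbb Z^3\oplus k\mathbb Z$. It contains two Jacobi groups, exchanged by $\tau_1\leftrightarrow\tau_2$. The first is generated by the integral translations, by
$$(\tau_1,\tau_2,z)\mapsto(\tau_1,\ \tau_2+2kz+k\tau_1,\ z+\tau_1),$$
and by the copy of $SL_2(\mathbb Z)$ that acts on $\tau_1$ and $z$ as in (1.1).

The blocks of a matrix on the indices $\{1,3\}$ and $\{2,4\}$, the latter rescaled to be integral, define a homomorphism $K(k)\to SL_2(\mathbb Z/k)^2$. It is reduction modulo $k$ on the two copies of $SL_2(\mathbb Z)$. It is trivial on the translations of $z$ by $1,\tau_1,\tau_2$. We let $\rho$ be the pullback of $\rho_k\otimes\rho_k$.

To an exponent $T$ we attach the form $\mathsf Q_T=d_1\mathsf X^2+j\mathsf{XY}+kd_2\mathsf Y^2$. A matrix $A=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\Gamma_0(k)$ acts on exponents by
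$$\mathsf Q_{AT}(\mathsf X,\mathsf Y)=\mathsf Q_T(a\mathsf X+c\mathsf Y,\ b\mathsf X+d\mathsf Y).$$
The Fourier coefficients of a holomorphic scalar form for $K(k)$ are invariant under this action. They are supported on positive semidefinite $\mathsf Q_T$. The matrices
$$A_1=\left(\begin{smallmatrix}1&-1\\0&1\end{smallmatrix}\right),\qquad A_2=\left(\begin{smallmatrix}1&0\\-k&1\end{smallmatrix}\right)$$
give the two elliptic transformations.

The group $K(k)$ preserves $\mathfrak d$ and $\|b\|$, and has finitely many orbits of Humbert surfaces of each discriminant [GH]. One admissible surface is
$$\mathcal H:\quad \tau_1\tau_2-k(z-\tfrac12)^2=-k/4 .$$

**Lemma 1.1.** *Consider a point on an admissible surface.*

1. *If $m_3\ne0$, then $y_1y_2-ky_3^2\le\mathfrak d/4km_3^2$. If moreover $\mathfrak d=k^2$ and $|m_3|=1$, the surface is an integral translate of $\mathcal H$.*
2. *If $m_3=0$, then either the surface is $z=-m_0/b$ with $|b|\le k$, or $\min(y_1,y_2)\le2k|y_3|$.*

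*Proof.* Let $\lambda_1,\lambda_2$ be the eigenvalues of the real part of the period matrix relative to its imaginary part. Then
$$|\tau_1\tau_2-kz^2|=(y_1y_2-ky_3^2)\sqrt{(1+\lambda_1^2)(1+\lambda_2^2)}.\tag{1.2}$$
If $m_3\neq0$, a real translation turns the equation into $kz^2-\tau_1\tau_2=\mathfrak d/4km_3^2$. If $\mathfrak d=k^2$, then $b\equiv k$ modulo $2k$. This proves (1).

If $m_3=0$, then $\mathfrak d\le b^2$ gives $m_1m_2\ge0$, and $\mathfrak d\le k^2$ gives $b^2\le k^2+4km_1m_2$. So $|b|\le2k(|m_1|+|m_2|)$ unless $m_1=m_2=0$. Taking imaginary parts proves (2). ∎

### 1.3. Mukai vectors

In $H^*(X)$ we have $D^2=W_i^2=0$, $DW_1W_2=[\mathrm{pt}]$ and $E_1E_2=0$. For $\epsilon,\epsilon'\in E_i$ we have $\epsilon D=\epsilon W_i=0$ and $\epsilon\epsilon'=-(\epsilon|\epsilon')DW_i$. Also $\sqrt{\mathrm{td}_X}=1+(f_1+f_2)/2$.

Let $V_i=\mathbb Z1\oplus\mathbb ZW_i$ and $\Lambda=V_1\otimes V_2$. For $\alpha\in K(X)$ write
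$$\mathrm{ch}(\alpha)\sqrt{\mathrm{td}_X}=v+Du+x,\qquad v\in\Lambda,\quad u\in\Lambda_{\mathbb Q},\quad x\in(E_1\otimes V_2\oplus V_1\otimes E_2)_{\mathbb Q}.$$
We identify $\alpha$ with $(v,u,x)$. Here $v$ is the Chern character of the restriction to an abelian fiber. The lattice $\Lambda$ carries the Mukai pairing, with
$$w^2=\langle w,w\rangle=2ab-2rs\quad\text{for } w=r+aW_1+bW_2+sW_1W_2 .$$
Twisting by $\mathcal O(D)$ adds $v$ to $u$, and $\chi(\alpha,Dw)=-\langle v,w\rangle$.

The functor $\mathsf T_i=\mathrm{Cone}(\pi_i^*R\pi_{i*}\to\mathrm{id})$ is an autoequivalence of $D^b(X)$ (see [OS, §1]). Let $\mathcal G_i$ be the group generated by $\mathsf T_i$, by $\otimes\mathcal O(\sigma_i)$ and by $[2]$.

**Lemma 1.2.** *An element of $\mathcal G_i$ acts on $(v,u,x)$ through an element of $SL(V_i)$, followed by adding a multiple of $v$ to $u$. The map $\mathcal G_i\to SL(V_i)$ is onto.*

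*Proof.* Take $i=1$. Multiplication by $e^{\sigma_1}=(1+W_1)e^{-D/2}$ has this form. Write a Mukai vector as $M+M'W_1+x_1$, with $M,M'\in H^*(R_2)$ and $x_1\in E_1\otimes V_2$. By Grothendieck–Riemann–Roch, $\pi_1^*R\pi_{1*}$ sends it to
$$(1+DW_1/2)\big(M'(1-D/2)+MD/2\big).$$
So $\mathsf T_1$ sends it to $e^{-D/2}(M-M'+M'W_1)+x_1$. The two unipotent matrices obtained generate $SL(V_1)$. ∎

Ideal sheaves of degree $k$ have $v=v_k:=1-kW_1W_2$, with $v_k^2=2k$. Let $g_1\in SL(V_1)$ send $1\mapsto a+cW_1$ and $W_1\mapsto b+dW_1$. It extends to a pair $g=(g_1,g_2)$ fixing $v_k$ exactly when $k\mid c$. The pair is unique, with $g_2^{-1}$ sending $1\mapsto a-kbW_2$ and $W_2\mapsto-c/k+dW_2$. So the stabilizer of $v_k$ is $\Gamma_0(k)$.

For a class with $v=v_k$, write $x=(\epsilon_1-\gamma_1W_2)+(\epsilon_2-\gamma_2W_1)$. Define $T(\alpha)=(d_1,d_2,j)$ by
$$u+\mathsf q_1+\mathsf q_2\equiv-d_1W_2-d_2W_1-jW_1W_2\pmod{\mathbb Qv_k}.$$
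Here
$$\mathsf q_1=\tfrac12|\epsilon_1|^2W_1-(\epsilon_1|\gamma_1)W_1W_2+\tfrac1{2k}|\gamma_1|^2W_2,$$
and $\mathsf q_2$ is obtained by exchanging the indices.

**Lemma 1.3.** *Twisting $\alpha$ by $\mathcal O(-c_1(\alpha))$ changes neither $T(\alpha)$ nor $\gamma_1,\gamma_2$. For an ideal sheaf, $T(\alpha)$ is the exponent in (A). If $g$ corresponds to $A\in\Gamma_0(k)$, then $T(g\alpha)=AT(\alpha)$.*

*Proof.* Multiplying by $e^{-\epsilon_1}$ removes $\epsilon_1$ from $x$ and adds the first two terms of $\mathsf q_1$ to $u$. This gives the first claim. The second is immediate from $\mathrm{ch}=(1,0,-\beta,-j)$.

Contraction with $v_k$ is the equivariant map $\varphi:V_2\to V_1$ with $\varphi(1)=kW_1$ and $\varphi(W_2)=1$. For $x_1=\epsilon_1-\gamma_1W_2$, the tensor $(x_1|x_1)$ lies in $V_2\otimes V_2$, and
$$(\varphi\otimes1)(x_1|x_1)\equiv2k\,\mathsf q_1\pmod{v_k}.$$
So $\mathsf q_1$ is equivariant, and likewise $\mathsf q_2$. Finally $1\otimes\varphi$ identifies $\Lambda_{\mathbb Q}/\mathbb Qv_k$ with $\mathrm{Sym}^2V_{1,\mathbb Q}$. It sends $d_1W_2+d_2W_1+jW_1W_2$ to $\mathsf Q_T(1,W_1)$. ∎

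### 1.4. The key property

Call $v$ *$f_i$-coprime* if its rank $r$ is positive and prime to the fiber degree $c_1\cdot f_i$. For a class $\alpha$ with such a $v$, let $I_i(\alpha)$ be the Behrend-weighted Euler characteristic of the moduli space of *$f_i$-stable* sheaves. These are the torsion-free sheaves that are stable on the generic fiber of $\pi_i$. The space has finite type by §4.1. In rank one, $I_1=I_2$ is the invariant $P_{j,\beta}$ of the untwisted class.

**Definition 1.4.** Let $v^2=2k>0$. A vector $w\in\Lambda$ is *admissible* for $v$ if
$$w^2\ge0,\qquad(v-w)^2\ge0,\qquad\langle w,v-w\rangle>\sqrt{w^2(v-w)^2}.$$
Put $B_w=1-(-1)^{\langle v,w\rangle}e^w$. For functions $I,I'$ on the classes with this $v$, write $I\sim I'$ if some product $\Pi$ of binomials $B_w$, with $w$ admissible, satisfies
$$\Pi\cdot\sum_u(I-I')(v,u,x)\,e^u=0\qquad\text{for all }x.$$
The sums here are two-sided formal series.

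This is an equivalence relation, and it is transported by the groups $\mathcal G_i$.

**Proposition 1.5.** *Let $v^2=2k>0$.*

(a) *If $v$ is both $f_1$-coprime and $f_2$-coprime, then $I_1\sim I_2$.*

(b) *If $v$ is $f_i$-coprime, $\mathsf g\in\mathcal G_i$, and $\mathsf gv$ has positive rank, then $I_i\sim I_i\circ\mathsf g$.*

## 2. Proof of Theorem 1

We fix $k$ and write $h=h^{(k)}$. For a series $\Phi$, let $\Phi\circ A$ be the series whose coefficient at $T$ is that of $\Phi$ at $AT$.

### 2.1. The hidden symmetry

**Lemma 2.1.** *Let $A\in\Gamma_0(k)$ have $a>0$. There is a product $\Pi_A$ of binomials $1-\mathbf q^{T_0}$, each vanishing only on admissible surfaces, with the following property. For every $\mu$ there is $\mu'$ such that*
$$\Pi_A\,h_\mu=\pm\,\Pi_A\,(h_{\mu'}\circ A).$$
*For $A=A_1$ and $A=A_2$ we have $\mu'=\mu$, and the sign is $+$.*

*Proof.* Lift the pair $(g_1,g_2)$ attached to $A$ to $\mathsf g_i\in\mathcal G_i$. The vector
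$$g_1v_k=a+cW_1-kbW_2-kdW_1W_2$$
has rank $a$ and fiber degrees $c$ and $-kb$. Both are prime to $a$. Proposition 1.5 therefore gives, on the classes with $v=v_k$,
$$I_1\ \sim\ I_1\circ\mathsf g_1\ \sim\ I_2\circ\mathsf g_1\ \sim\ I_2\circ\mathsf g_2\mathsf g_1 .$$
By Lemma 1.3, the two ends are the coefficients of $h_\mu$ and of $h_{\mu'}\circ A$, apart from the signs $(-1)^j$.

Let $w$ be admissible, with $w\equiv-m_1W_2-m_2W_1-bW_1W_2$ modulo $v_k$. Then $\langle v_k,w\rangle\equiv b$ modulo $2k$, and
$$b^2-4km_1m_2=\langle v_k,w\rangle^2-2kw^2=\langle w,v_k-w\rangle^2-w^2(v_k-w)^2 .$$
This number is positive. It is at most $\langle v_k,w\rangle^2$ and, by symmetry, at most $\langle v_k,v_k-w\rangle^2$. These two pairings are positive and add up to $2k$. So the surfaces $m_1\tau_1+m_2\tau_2+bz\in\mathbb Z$ are admissible.

Inserting the signs $(-1)^j$ turns $B_w$ into $1-q_1^{m_1}q_2^{m_2}\zeta^b$. The character $(-1)^{\langle v_k,w\rangle}$ of $\Lambda$ is invariant under $\Gamma_0(k)$. Hence the signs on the two sides agree up to a constant.

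For $A_1$, the class $x=-\gamma_1W_2-\gamma_2W_1$ goes to $x+\gamma_2$. So $\mu'=\mu$, and $j$ changes by the even number $2kd_2$. The case of $A_2$ is symmetric. ∎

### 2.2. Clearing the poles

Choose a finite generating set of $\Gamma_0(k)/\pm1$ that is closed under inverses and contains $A_1,A_2$. We can represent its elements by matrices with $a>0$. For $k>1$ the entry $a$ is never zero, and for $k=1$ the matrices $A_1,A_2$ generate.

The admissible surfaces form an algebraic divisor in the Baily–Borel compactification. Fix a point $p\in\mathfrak h_k$ outside them. By ampleness there is a cusp form $G_0$ for $K(k)$ that vanishes on all of them but not at $p$. Put $G=G_0^N$, where $N>k$ exceeds the number of factors of $\Pi_A$ for each generator $A$.

**Lemma 2.2.** *The formal series $\widetilde h=Gh$ is supported on positive semidefinite $\mathsf Q_T$. Each of its components is invariant under $A_1$ and $A_2$.*

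*Proof.* The series $h_\mu$ lies in the ring
$$\mathcal R=\mathbb C((\zeta))[[q_1^{1/2k},q_2^{1/2k}]][(q_1q_2)^{-1}],$$
and $h_{\mu'}\circ A$ lies in $\mathcal R\circ A$. A series with semidefinite support lies in both rings.

For a generator $A$, the function $G'=G/\Pi_A$ is holomorphic. We claim that its Fourier series has semidefinite support. It suffices to divide by one binomial $1-\mathbf q^{T_0}$. As $\mathsf Q_{T_0}$ is indefinite, a line $T+\mathbb ZT_0$ meets the semidefinite cone in a bounded segment. On each half-line outside that segment, the coefficients of the quotient are constant. The series converges at points with $|\mathbf q^{T_0}|>1$ and at points with $|\mathbf q^{T_0}|<1$, so both constants vanish.

By Lemma 2.1 and the invariance of $G$,
$$Gh_\mu=G'\cdot(\Pi_Ah_\mu)=\pm G'\cdot\big(\Pi_A(h_{\mu'}\circ A)\big)=\pm(Gh_{\mu'})\circ A .$$
This proves the second claim. It also shows that the union of the supports of the $\widetilde h_\mu$ is stable under $\Gamma_0(k)$.

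Since $N>k$, every exponent in this union has $d_1\ge0$. Hence $\mathsf Q_T(a,b)\ge0$ for every first row $(a,b)$ of a matrix in $\Gamma_0(k)$. The ratios $b/a$ are dense in $\mathbb R$, so $\mathsf Q_T$ is semidefinite. ∎

### 2.3. Convergence

**Lemma 2.3.** *Let $\phi=\sum c(n,j)q^n\zeta^j$ be a formal series supported on $n\geq0$, $j^2\le4mn$, and obeying the elliptic law of index $m\ge0$. Suppose that its Taylor coefficients in $z$ converge for $|q|<1$ and obey the modular law of weight $w$ and index $m$. Then $\phi$ is a holomorphic Jacobi form.*

*Proof.* The case $m=0$ is clear. Otherwise $\phi=\sum_{r\bmod2m}a_r(q)\vartheta_{m,r}(\tau,z)$ with formal series $a_r$. A nonzero theta function of index $m$ has $2m$ zeros modulo periods. So the Taylor coefficients of the $\vartheta_{m,r}$ of orders $0,\dots,2m$ form a matrix of rank $2m$ at every $\tau$. By Cramer's rule, the $a_r$ converge near $q=0$ and continue holomorphically to the upper half-plane. Thus $\phi$ is holomorphic, and the modular law holds as an identity of functions. ∎

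Let $K'$ be generated by $-1$ and the kernel of $K(k)\to SL_2(\mathbb Z/k)^2$, and let $\Sigma=K(k)/K'$. Since $h_{-\mu}=h_\mu$, the vector $\widetilde h^\sigma=\rho(\sigma)\widetilde h$ is well defined for $\sigma\in\Sigma$. For a holomorphic modular form $F$ for $K'$, an index $\mu$ and an integer $n\ge1$, put
$$\Phi=\sum_{\sigma\in\Sigma}(F|\sigma)\,\big(\widetilde h^\sigma_\mu\big)^n.\tag{2.1}$$

By (1.1) and Lemma 2.2, an element $\delta$ of either Jacobi group formally sends $\widetilde h^\sigma$ to $\widetilde h^{\sigma\delta}$. For the modular generators, this is an identity of Laurent series in $z$ for each Fourier–Jacobi coefficient. The expansions in $z$ and in $\zeta$ are compatible, because each coefficient of $q_1^{d_1}q_2^{d_2}$ is a rational function of $\zeta$.

Hence $\Phi$ has integral exponents, and Lemma 2.3 applies to its coefficients in $q_2$ and to its coefficients in $q_1$. Applying (C) to the symmetric and antisymmetric parts, we find that $\Phi$ is a holomorphic modular form for $K(k)$.

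Forms of large weight for $K'$ separate a free orbit of $\Sigma$. So we can choose $F_1,\dots,F_{|\Sigma|}$ of the same weight with $\mathcal W=\det(F_i|\sigma)\not\equiv0$. Solving (2.1) shows that $\mathcal W\,(\widetilde h^\sigma_\mu)^n$ is the expansion of a holomorphic function for every $n$.

The case $n=1$ shows that $\widetilde h$ is meromorphic. It transforms under $K(k)$ by $\rho$, by uniqueness of the solution of (2.1). All powers of $\widetilde h_\mu$ have the common denominator $\mathcal W$, so $\widetilde h$ is holomorphic.

Thus $\widetilde h/G$ is a meromorphic form of weight $-10$ and type $\rho$. It does not depend on $G$, because $\mathcal R$ is an integral domain. It is therefore regular at every point $p$ outside the admissible surfaces.

By Lemma 1.1, its only poles in the region $|y_3|<1$, $y_1,y_2\gg0$ are at finitely many values of $\zeta$. It is also a quotient of functions of $q_1^{1/2k},q_2^{1/2k},\zeta$ that are holomorphic at $q_1=q_2=0$. So away from those values it has a convergent Laurent expansion in $q_1^{1/2k},q_2^{1/2k}$, with exponents bounded below. Multiplying by $G$ identifies this expansion with $h$. This proves Theorem 1. ∎

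## 3. Proof of Theorems 2 and 3

### 3.1. The highest pole

Put
$$\mathcal F_k=\sum_{D\cdot\beta=k}\sum_gn_{g,\beta}(2\sin\pi z)^{2g-2}Q^\beta .$$
The Gopakumar–Vafa formula reads
$$\log(Z/Z_0)=\sum_{k,\ell\ge1}\frac{t^{k\ell}}{\ell}\,\mathcal F_k(\ell\tau_1,\ell\tau_2,\ell z,\ell\mathbf z_1,\ell\mathbf z_2).\tag{3.1}$$

**Lemma 3.1.** *Every component of $h^{(k)}$ has a double pole along $\mathcal H$. Its leading coefficient vanishes nowhere on $\mathcal H$.*

*Proof.* A term of (3.1) has a pole at $z=-1/k$ only if $k\mid\ell$. So the only polar contribution to $Z_k$ there is the $k$-fold cover of the genus zero part of $\mathcal F_1$. We have $\Theta_{1,0}(k\tau,k\mathbf z)=\Theta_{k,0}(\tau,\mathbf z)$. By (B),
$$\lim_{z\to-1/k}(2\sin k\pi z)^2\,h^{(k)}_\mu=\frac{\delta_{\mu,0}}{k}\big(\eta(\tau_1)\eta(k\tau_1)\eta(\tau_2)\eta(k\tau_2)\big)^{-12}.$$

Apply $S=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ in both copies of $SL_2(\mathbb Z)$. The resulting map is
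$$(\tau_1,\tau_2,z)\mapsto(-\tau_2,-\tau_1,z)/(\tau_1\tau_2-kz^2),$$
and it takes $\mathcal H$ to $z=-1/k$. All entries of $\rho_k(S)\otimes\rho_k(S)$ have absolute value $k^{-8}$. The lemma follows from Theorem 1. ∎

### 3.2. Proof of Theorem 2

There are finitely many $\mu$, so we fix one and a lift $(\gamma_1,\gamma_2)$. Consider
$$\mathcal E=\sum_{\beta,j}(-1)^j\Omega(\beta,j)\,\mathbf q^T,$$
summed over the classes of degree $k$ with these $\gamma_i$. Up to a monomial, it is a coefficient of $(2\sin\pi z)^4\mathcal F_k$ in the variables $\mathbf z_i$. Inverting (3.1) gives
$$\mathcal E=(2\sin\pi z)^4\,(q_1q_2)^{-1/2}\big(h^{(k)}_\mu/Z_0+\cdots\big).$$
The omitted terms form a polynomial in the functions $h^{(k')}_{\mu'}(\ell\tau_1,\ell\tau_2,\ell z)$ with $k'<k$ and $\ell k'\le k$. Its coefficients are holomorphic functions of $(\tau_1,\tau_2)$, built from $\eta$ and theta constants. So $\mathcal E$ is meromorphic on $\mathfrak h_k$.

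For small $\varepsilon'>0$, consider the region
$$\mathcal U=\{(2C)^{-1}<y_1/y_2<2C,\quad y_1y_2>k/4-\varepsilon',\quad|y_3|<\varepsilon'\}.$$
By Lemma 1.1, applied to $k$ and to each $k'$, the poles of $\mathcal E$ in $\mathcal U$ lie on translates of $\mathcal H$ or on surfaces $z=\text{const}$. The latter do not occur, because the coefficients of the $q$-expansion of $\mathcal E$ are Laurent polynomials in $\zeta$. By Lemma 3.1, $\mathcal E$ has a double pole along $\mathcal H\cap\mathcal U$ with nowhere vanishing leading coefficient.

Let $y^*$ minimize $d_1y_1+d_2y_2+jy_3$ on the hyperboloid $y_1y_2-ky_3^2=k/4$. The minimum is $\mathcal S/2\pi$, where
$$\mathcal S=2\pi\sqrt{kd_1d_2-j^2/4}.$$
For small $\varepsilon$, the point $y^*$ stays in a compact subset of the base of $\mathcal U$.

We compute the coefficient of $\mathbf q^T$ by integrating over a period cell with imaginary part $(y_1^*,y_2^*+\varepsilon'',y_3^*)$, for small $\varepsilon''>0$. As a function of $\tau_2$, the integrand has its poles at the translates of
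$$\psi(\tau_1,z)=(kz^2-kz)/\tau_1 .$$
Apply (1.2) with $z-\frac12$ in place of $z$. It shows that $\operatorname{Im}\psi\le y_2^*$ on the contour, with equality only at $\operatorname{Re}\tau_1=0$, $\operatorname{Re}z=\frac12$. It also shows that the Hessian of $\operatorname{Im}\psi$ there is negative definite.

Choose a smooth cutoff in $(\operatorname{Re}\tau_1,\operatorname{Re}z)$ that equals $1$ where $\operatorname{Im}\psi\ge y_2^*-2\varepsilon''$ and is supported where $\operatorname{Im}\psi\ge y_2^*-3\varepsilon''$. In the part of the integral carrying the cutoff, move $\operatorname{Im}\tau_2$ down to $y_2^*-4\varepsilon''$. This crosses exactly one pole. In the other part, move it down to $y_2^*-\varepsilon''$, which crosses none. The shifted integrals are $O(e^{\mathcal S-2\pi\varepsilon''d_2})$.

The residue contributes
$$\iint(d_2\,\mathsf a+\mathsf b)\;\mathbf e(-d_1\tau_1-d_2\psi-jz)\,d\tau_1\,dz,$$
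where $\mathsf a,\mathsf b$ are smooth and compactly supported, and $\mathsf a\neq0$ at the center. The center is a critical point of the phase, by the choice of $y^*$. It is the unique maximum of the modulus of the exponential, and it is nondegenerate. By Laplace's method in two variables, the absolute value of the integral is comparable to $d_2\cdot d_2^{-1}e^{\mathcal S}$, uniformly in the direction of $T$. Hence $|\Omega(\beta,j)|\asymp e^{\mathcal S}$. ∎

### 3.3. Proof of Theorem 3

We may assume $0<z<1$. Suppose that $Z$ converges absolutely at some point. Keep only the terms with $\gamma_1=\gamma_2=0$. Then there is $y_0$, independent of $k$, such that $h_0^{(k)}(\tau_1,\tau_2,z)$ is holomorphic for $y_1,y_2>y_0$.

The slice of $\mathcal H$ at $z$ is the curve $\tau_1\tau_2=-kz(1-z)$. Since $z$ is irrational, no other Humbert surface contains this curve. By Lemma 3.1, $h_0^{(k)}(\cdot,\cdot,z)$ has a pole along it. For $kz(1-z)>y_0^2$, the curve meets the region $y_1,y_2>y_0$. This is a contradiction. ∎

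## 4. Proof of a key property

We now prove Proposition 1.5. Write $\Delta=c_1^2-2r\,\mathrm{ch}_2$, so that $\Delta\cdot D=v^2$. If $\alpha=\sum\alpha_i$ with positive ranks, and $\xi_i=c_1(\alpha_i)/r_i-c_1(\alpha)/r$, then
$$\Delta(\alpha)/r=\sum\Delta(\alpha_i)/r_i-\sum r_i\xi_i^2.\tag{4.1}$$

### 4.1. Boundedness

Let $H=aW_1+bW_2$ with $a,b$ positive integers, and choose $c$ so that $\omega=H+cD$ is ample. Let $\mathcal C$ be the category of torsion-free sheaves whose restriction to the generic fiber of $X\to\mathbb P^1$ is $\mu_H$-semistable of a given slope. On $\mathcal C$ we use the slope $\theta=c_1\cdot\omega^2/r$.

**Lemma 4.1.**

1. *Sheaves in $\mathcal C$ satisfy $v^2\ge0$ and $\Delta\cdot\omega\ge0$.*
2. *Fix $v$, $c_1$ and an upper bound for $\Delta\cdot\omega$. For $t\gg0$, the $\theta$-semistable sheaves in $\mathcal C$ with these invariants are exactly the $\mu_{\omega+tD}$-semistable ones. Their $\mathrm{ch}_2$ takes finitely many values, their $\mathrm{ch}_3$ is bounded above, and those of a given class form a bounded family.*

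*Proof.* These sheaves are semistable for the pair of nef classes $(D,\omega)$. So (1) is the Bogomolov inequality in the form of [La, Theorem 3.2].

We have $(\omega+tD)^2=\omega(\omega+2tD)$. For a given sheaf, the values $t\geq0$ at which it is semistable form an interval. This interval is unbounded exactly when the sheaf is $\theta$-semistable in $\mathcal C$.

At a positive endpoint $t$, the sheaf has two semistable factors whose slope difference $\xi$ satisfies $\xi\omega(\omega+2tD)=0$ and $\xi\omega D\ne0$. The Bogomolov inequality and (4.1) bound $-\xi^2\omega$ from above. The Hodge index theorem gives
$$-\xi^2\omega\ \ge\ (\xi\omega D)^2\,\frac{\omega(\omega+2tD)^2}{(\omega^2D)^2},$$
and the right side grows linearly in $t$. So the endpoints are bounded. The remaining claims follow from [La, Theorem 4.4]. ∎

Let $v$ be $f_1$-coprime. Call $H$ a *wall* if $v=v'+v''$ with positive ranks, equal $H$-slopes, and $v'^2,v''^2\ge0$. By coprimality the slope difference $\xi$ is nonzero on the fiber, so $\xi^2D<0$. By (4.1) it ranges over a finite set. Hence there are finitely many walls up to scaling.

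Between consecutive walls, $\mu_H$-semistability on the generic fiber is constant and implies stability. In the chamber with $b\gg a$ it is $f_1$-stability. So Lemma 4.1 applies to $f_1$-stable sheaves, and by symmetry to $f_2$-stable ones.

### 4.2. Change of polarization

To prove Proposition 1.5(a), it suffices to cross one wall $H$. Put $\kappa=c_1\cdot f_1/r$. The sheaves that are stable on the two sides are those $E\in\mathcal C$ with $\pm(\kappa(E')-\kappa(E))<0$ for every proper nonzero subsheaf $E'$ such that $E',E/E'\in\mathcal C$. Let $I^\pm$ be their invariants.

Consider decompositions $\alpha=\alpha_1+\dots+\alpha_m$ into classes of $\theta$-semistable sheaves in $\mathcal C$. For $i<m$ put
$$w_i=v_1+\dots+v_i,\qquad s_i=\theta(\alpha_i)-\theta(\alpha_{i+1}),\qquad\kappa_i=\kappa(w_i)-\kappa(v).$$
Here $v_i$ denotes the $\Lambda$-component of $\alpha_i$. Coprimality gives $\kappa_i\neq0$.

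By (4.1) and Lemma 4.1(1), the $v_i$ lie in a finite set that depends only on $v$. Each $w_i$ is admissible. Indeed $w=w_i$ and $w'=v-w_i$ come from sheaves in $\mathcal C$, so they have nonnegative squares. If $r',r''$ are their ranks and $\xi$ is their slope difference, then
$$\frac{2\langle w,w'\rangle}{r'r''}=\frac{w^2}{r'^2}+\frac{w'^2}{r''^2}-\xi^2D>\frac{2\sqrt{w^2w'^2}}{r'r''}.$$

Write $\alpha_i=\alpha_i^0\otimes\mathcal O(n_iD)$ with $0\le\theta(\alpha_i^0)<D\omega^2$, and put $p_i=n_i-n_{i+1}$. Then
$$\alpha=\sum\alpha_i^0+D\Big(n_mv+\sum_{i<m}p_iw_i\Big),\qquad s_i=(D\omega^2)\,p_i+O(1).\tag{4.2}$$

Fix $\alpha$. The form $\xi^2\omega$ is negative definite on $\{\xi:\xi D\omega=0\}/D$. By (4.1) and Lemma 4.1, the classes $\mathrm{ch}_{\le2}(\alpha_i^0)$ lie in a finite set, and $\mathrm{ch}_3(\alpha_i^0)$ is bounded above. Apply the functional $w\mapsto c_1(w)\cdot f_1-\kappa(v)\,\mathrm{rk}(w)$ to the $u$-component of (4.2). This involves only $\mathrm{ch}_{\le2}$, and it gives
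$$\sum_{i<m}\mathrm{rk}(w_i)\,\kappa_is_i=O(1).\tag{4.3}$$

**Lemma 4.2.** *Let $1^\pm(\alpha)$ and $1^\theta(\alpha_i)$ be the Hall algebra elements of the corresponding stacks of semistable sheaves. Then*
$$1^\pm(\alpha)=\sum\ \prod_{i<m}\big(\mathbb 1_{s_i>0}-\mathbb 1_{\pm\kappa_i>0}\big)\ 1^\theta(\alpha_1)*\dots*1^\theta(\alpha_m),$$
*and the sum is finite.*

*Proof.* Take the sign $+$. A nonzero coefficient forces $\kappa_is_i\le0$ for all $i$. By (4.3) the $s_i$ are bounded, so the sum is finite.

For finite $\delta$, consider the slope $\theta+\delta\kappa$ on $\mathcal C$. Combine the inverted Harder–Narasimhan recursion [Re] for this slope with the Harder–Narasimhan filtration for $\theta$, as in [Jo, Theorem 5.2]. This gives the same formula for the $(\theta+\delta\kappa)$-semistable stack, with $\kappa_i$ replaced by $\theta_i+\delta\kappa_i$. Here $\theta_i=\theta(\alpha_1+\dots+\alpha_i)-\theta(\alpha)$. The formula holds over each open substack of finite type, where the sums are finite by Grothendieck's lemma.

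In this formula, a nonzero coefficient forces $s_i(\theta_i+\delta\kappa_i)\le0$ for all $i$. Summation by parts and (4.3) give
$$\sum_ir_i\big(\theta(\alpha_i)-\theta(\alpha)\big)^2=\sum_{i<m}\mathrm{rk}(w_i)\,s_i\theta_i\ \le\ -\delta\sum_{i<m}\mathrm{rk}(w_i)\,\kappa_is_i=O(\delta).$$
So $\theta_i=O(\sqrt\delta)$, and $\theta_i+\delta\kappa_i$ has the sign of $\kappa_i$ for large $\delta$. The two sums therefore agree for $\delta\gg0$. A given sheaf is $(\theta+\delta\kappa)$-semistable for all large $\delta$ exactly when it is stable on the $+$ side. This proves the lemma. ∎

Let $J(\alpha_i)$ be the Joyce–Song invariant for $\theta$-semistability. By Lemma 4.1 it is the usual invariant for $\mu_{\omega+tD}$, and it is unchanged by twisting with $\mathcal O(D)$.

Expand each $1^\theta$ in Lemma 4.2 as an exponential of Joyce's $\epsilon$-elements. The coefficient of $\epsilon(\alpha_1)*\dots*\epsilon(\alpha_m)$ becomes
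$$U^\pm=\sum_{\text{blocks}}\frac1{\prod(\text{block length})!}\prod_{i\text{ inside a block}}\mathbb 1_{s_i=0}\prod_{i\text{ between blocks}}\big(\mathbb 1_{s_i>0}-\mathbb 1_{\pm\kappa_i>0}\big),$$
where we sum over the divisions of $\{1,\dots,m\}$ into consecutive blocks. The resulting expression is a Lie polynomial [Jo, Theorem 5.4]. So we may replace each product by $1/m$ times the iterated commutator. The integration map [JS, Theorem 5.14] then gives, up to a sign depending only on $m$ in each term,
$$I^\pm(\alpha)=\sum\frac{U^\pm}m\prod_{i=2}^m(-1)^{\chi(\alpha_{<i},\alpha_i)}\chi(\alpha_{<i},\alpha_i)\prod_{i=1}^mJ(\alpha_i^0),$$
where $\alpha_{<i}=\alpha_1+\dots+\alpha_{i-1}$.

Now fix the $\alpha_i^0$ and the blocks, and sum over the twists $n_i$. The Euler forms give a polynomial of degree less than $m$ in the $p_i$. Their signs give a constant times $\prod(-1)^{\langle v,w_i\rangle p_i}$. By (4.2), the contribution to $\sum_uI^\pm e^u$ is $\sum_ne^{nv}$ times a finite combination of products of series
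$$\sum_{p\in\mathbb Z}p^{\,l}\,\mathsf u_i^\pm(p)\,\big((-1)^{\langle v,w_i\rangle}e^{w_i}\big)^p,\qquad l<m .$$

Each $\mathsf u_i^\pm$ is constant for $p\gg0$ and for $p\ll0$, and $\mathsf u_i^+-\mathsf u_i^-$ is constant. So multiplication by $B_{w_i}^{\,m}$ turns this series into a Laurent polynomial that does not depend on the sign $\pm$. We have $m\le r$, and $w_1,\dots,w_{m-1}$ are distinct. Hence $\prod_wB_w^{\,r}$, taken over the finitely many $w$ that can occur, annihilates the difference. This proves Proposition 1.5(a). ∎

### 4.3. Wall-crossing with one-dimensional sheaves

For the rest of the paper we fix one elliptic fibration $\pi:X\to R$ with fiber class $f$, and drop the index from $I_i$. We use the slope $\chi/(\omega\cdot\beta)$ on $\mathrm{Coh}_{\le1}(X)$, with value $+\infty$ on sheaves of dimension zero.

For $\gamma=(\beta,n)$, let $N_\gamma$ be the Joyce–Song invariant of semistable sheaves with curve class $\beta$ and $\chi=n$. It is invariant under $n\mapsto-n$ by duality, and under twisting by line bundles [JS, Theorem 6.16]. It vanishes for $\beta=0$, since the Euler number is zero [JS, §6.3].

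Let $\mathcal T\subset\mathrm{Coh}_{\le1}(X)$ be a torsion class of one of two kinds:

- $\mathcal T_\delta$, the sheaves whose Harder–Narasimhan slopes all exceed an irrational number $\delta$;
- the sheaves supported on fibers of $\pi$ whose slopes are all at least a given number.

A *$\mathcal T$-object* is a complex $E$ in degrees $0,1$ such that $\mathcal H^0(E)$ is $f$-stable, $\mathcal H^1(E)\in\mathcal T$, and $\mathrm{Hom}(\mathcal T[-1],E)=0$. Such an object is simple. Let $I^{\mathcal T}(\alpha)$ be the Behrend-weighted count of $\mathcal T$-objects.

Fix an $f$-coprime pair $(r,c_1)$ and put $\chi(\gamma)=rn-c_1\cdot\beta$. Write $\mathbf I=\sum I(\alpha)e^\alpha$, summed over the classes with this rank and first Chern class, and define $\mathbf I^{\mathcal T}$ in the same way.

**Lemma 4.3.** *With the sum taken over the classes of semistable sheaves in $\mathcal T$,*
$$\mathbf I=\exp\Big(\sum_\gamma(-1)^{\chi(\gamma)-1}\chi(\gamma)N_\gamma\,e^{-\gamma}\Big)\,\mathbf I^{\mathcal T}.\tag{4.4}$$
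*For $\mathcal T$-objects we have $v^2\ge0$, and $\mathrm{ch}_3$ is bounded above when $\mathrm{ch}_{\le2}$ is fixed.*

*Proof.* We work in the heart $\langle\mathrm{Coh}_{\ge2},\mathrm{Coh}_{\le1}[-1]\rangle$, whose stack of objects is open [BCR]. It contains $\mathrm{Coh}_{\le1}[-1]$ as a Serre subcategory. Let $\mathcal Q$ consist of the objects with $\mathcal H^0$ $f$-stable and $\mathcal H^1\in\mathcal T$. For these,
$$\Delta(E)=\Delta(\mathcal H^0)+2r[\mathcal H^1],\qquad\mathrm{ch}_3(E)=\mathrm{ch}_3(\mathcal H^0)-\chi(\mathcal H^1).$$
The slopes of $\mathcal H^1$ are bounded below. With Lemma 4.1, this shows that $\mathcal Q$ is bounded in each class, and it proves the last claim. It also shows that the products below are finite in each class.

Every $E\in\mathcal Q$ has a maximal subobject in $\mathcal T[-1]$. To see this, take an increasing chain of such subobjects. The sheaves $\mathcal H^0$ of the quotients increase inside $\mathcal H^0(E)^{\vee\vee}$, so they stabilize. After that, the sheaves $\mathcal H^1$ form a chain of quotients of a coherent sheaf, so they stabilize too. The quotient by the maximal subobject is a $\mathcal T$-object. Hence
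$$1_{f\text{-stable}}*1_{\mathcal T[-1]}=1_{\mathcal Q}=1_{\mathcal T[-1]}*1_{\mathcal T\text{-objects}} .$$

Factor $1_{\mathcal T[-1]}$ by slope and write each factor as an exponential of $\epsilon$-elements. Then apply the Poisson integration map, which exists for any open heart by [To, §2]. The Euler form vanishes on $\mathrm{Coh}_{\le1}(X)$, and we obtain (4.4), exactly as in [Br] and [To, §§3–4]. ∎

Derived duality exchanges $\mathcal T_\delta$-objects and $\mathcal T_{-\delta}$-objects. To see this, let $\mathcal P_X$ be the slope slicing on complexes with support of dimension at most one. Let $\phi\in(-1,0)$ be the phase of the objects of slope $\delta$ shifted by $[-1]$. A $\mathcal T_\delta$-object is the same as a complex that is an $f$-stable bundle off a curve and satisfies
$$\mathrm{Hom}(\mathcal P_X(>\phi),E)=0=\mathrm{Hom}(E,\mathcal P_X(<\phi)).$$
Duality sends the phase $\phi$ to $-1-\phi$, which gives the claim. In particular $\mathbf I^{\mathcal T_\delta}$ has finitely many terms for each $\mathrm{ch}_{\le2}$.

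**Lemma 4.4.**

1. *If $D\cdot\beta=0$, then $N_{(\beta,n)}=0$. Hence $I^{\mathcal T}=I$ for $\mathcal T$ of the second kind.*
2. *Put $I^\vee(\alpha)=I(\alpha^\vee)$. On the classes with $v^2=2k>0$ we have $I\sim I^\vee$. If $r>k$, then $I=I^\vee$.*

*Proof.* (1) Take the logarithm of (4.4) for $(r,c_1)=(1,0)$ and $\mathcal T=\mathcal T_\delta$, restricted to the classes with $D\cdot\beta=0$. By (B), the left side does not involve $\zeta$. Each coefficient of $\log\mathbf I^{\mathcal T_\delta}$ is a Laurent polynomial in $\zeta$. So $N_{(\beta,n)}=0$ for $n\gg0$, and then for all $n$ by periodicity.

(2) Apply (4.4) with $\mathcal T_{-\delta}$ to the dual classes. It shows that $\mathbf I^\vee$ is given by the right side of (4.4) for $\mathcal T_\delta$, with $\sum_{\text{slope}>\delta}$ replaced by $-\sum_{\text{slope}<\delta}$.

Fix $\beta$ with $\ell=D\cdot\beta>0$, and put $w=-\ell W_1W_2$. The invariant $N_{(\beta,n)}$ has period $\ell$ in $n$, and $\langle v,w\rangle=r\ell$. So multiplication by $B_w^2$ turns the two sums over $n$ into the same Laurent polynomial.

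Now expand the exponentials. A term contributing to our $v$ involves curve classes of degrees $\ell_1,\ell_2,\dots>0$, and a $\mathcal T_\delta$-object whose vector in $\Lambda$ has square $2k-2r\sum\ell_i$. This square is nonnegative. So there are at most $k/r$ factors, and each vector $-\ell_iW_1W_2$ is admissible. Therefore $\prod_{\ell\le k/r}B_{-\ell W_1W_2}^{\,2k}$ annihilates $\mathbf I-\mathbf I^\vee$ on these classes. For $r>k$ this product is empty. ∎

### 4.4. Fourier–Mukai transforms

For a closed point $s\in R$, let $E_s$ be the derived restriction of $E$ to the fiber $X_s$. Slope stability defines a slicing $\mathcal P$ of $D^b(X_s)$, in which sheaves have phases in $(0,1]$ and torsion sheaves have phase $1$.

By [BK], which includes nodal fibers, the group $\mathcal G_i$ preserves semistability on every fiber. It acts on phases through the universal cover of $SL_2(\mathbb Z)$, and transitively on the *rational* phases, those of nonzero objects. Duality sends the phase $\phi$ to $1-\phi$.

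We consider complexes $E$ such that $E_s$ is stable of a fixed phase $\phi_0$ for general $s$. We say that a condition holds *almost everywhere* if it holds for all but finitely many $s$.

**Lemma 4.5.** *Let $0<\phi_0<1$, and suppose that $E_s\in\mathcal P(0,1]$ almost everywhere.*

1. *$E$ is an $f$-stable sheaf if and only if $E_s\in\mathcal P(0,2]$ for all $s$.*
2. *Let $\phi\in(-1,0)$, and let $\mathcal T$ be the class of fiber sheaves with phases at least $\phi+1$. Then $E$ is a $\mathcal T$-object if and only if $E_s\in\mathcal P[\phi,\phi+2)$ for all $s$.*

*Conversely, $f$-stable sheaves and these $\mathcal T$-objects satisfy the hypothesis.*

*Proof.* The hypothesis says that, away from finitely many fibers, $E$ is a sheaf flat over $R$. As $E$ is locally free on the generic fiber, this is equivalent to being a torsion-free sheaf away from finitely many fibers. For $M\in D^b(X_s)$ we have
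$$\mathrm{Hom}(E,i_*M)=\mathrm{Hom}(E_s,M),\qquad\mathrm{Hom}(i_*M,E)=\mathrm{Hom}(M,E_s[-2]).$$
So the condition in (2) says that $\mathrm{Hom}(i_*\mathcal P(\ge\phi),E)$ and $\mathrm{Hom}(E,i_*\mathcal P(<\phi))$ vanish for all $s$. Testing these on the lowest and highest cohomology sheaves of $E$ gives the definition of a $\mathcal T$-object. The proof of (1) is the same, with $\mathcal P(>0)$ and $\mathcal P(\le0)$. ∎

Fix an $f$-coprime class $\alpha$, and let $\phi_0\in(0,1)$ be its phase on the fibers. For each rational $\nu\in(\phi_0-1,\phi_0)$, choose $\mathsf g_\nu\in\mathcal G_i$ taking $\nu$ to $0$. Let $r(\nu)>0$ be the rank of $\mathsf g_\nu\alpha$. It depends only on $\nu$ and $v$. A compact interval contains only finitely many $\nu$ with $r(\nu)$ below a given bound.

**Lemma 4.6.** *There is a constant $C(\alpha)$ with the following property. Let $\nu<\nu'$, and suppose that $r(\nu'')>C(\alpha)$ for all rational $\nu''$ strictly between them. Then*
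$$I(\mathsf g_\nu\alpha)=I^\vee(\mathsf g_{\nu'}\alpha).$$

*Proof.* We first show that, for $E$ of class $\alpha$,
$$E_s\in\mathcal P(\nu,\nu+1]\ \text{ almost everywhere}\iff E_s\in\mathcal P[\nu',\nu'+1)\ \text{ almost everywhere}.\tag{4.5}$$

Suppose that the right condition holds, and that the left one fails at a point $s_0$ where the right one holds. Fix a very ample class $L$ on $R$ that is large enough for the following choice. Take a general curve in $|L|$ through $s_0$. It avoids the finitely many exceptional points and is transverse to the discriminant, so its preimage $Y$ is a smooth surface.

On this curve only finitely many $E_s$ are not stable of phase $\phi_0$. Let $\nu''+1$ be the largest phase that occurs in them. Then $\nu<\nu''<\nu'$, and every $E_s$ on the curve lies in $\mathcal P(\nu'',\nu''+1]$. So $F=(\mathsf g_{\nu''}E)|_Y$ is a torsion-free sheaf of rank $r(\nu'')$ that is stable on the generic fiber. One of its fibers has torsion, so $F$ is not locally free. Hence
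$$\chi(F,F)\le\chi(F^{\vee\vee},F^{\vee\vee})-2r(\nu'').$$

The bundle $F^{\vee\vee}$ is simple on the generic fiber, and $K_Y$ is pulled back from the curve. By Serre duality, $\chi(F^{\vee\vee},F^{\vee\vee})\le1+h^0(K_Y)$. On the other hand $\mathsf g_{\nu''}$ commutes with $\otimes\pi^*L$, so
$$\chi(F,F)=-\chi(\alpha,\alpha\otimes\pi^*L^{-1}).$$
This bounds $r(\nu'')$ by a constant $C(\alpha)$, a contradiction. The other implication follows in the same way, with $\nu''$ the smallest phase and $F=(\mathsf g_{\nu''}E)^\vee|_Y$.

By Lemma 4.5(1), $I(\mathsf g_\nu\alpha)$ counts the complexes $E$ that satisfy the left side of (4.5) and have $E_s\in\mathcal P(\nu,\nu+2]$ for all $s$. Let $\bar\nu\in(-1,0)$ be the image of $\nu$ under $\mathsf g_{\nu'}$. By (4.5), these are exactly the $E$ for which $(\mathsf g_{\nu'}E)^\vee$ has fibers in $\mathcal P(0,1]$ almost everywhere and in $\mathcal P[-1-\bar\nu,1-\bar\nu)$ everywhere.

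By Lemma 4.5(2), these duals are the $\mathcal T$-objects for a class $\mathcal T$ of the second kind. Equivalences and duality preserve the Behrend function on the stack of complexes. Now apply Lemma 4.4(1). ∎

*Proof of Proposition 1.5(b).* After an even shift, $\mathsf g$ takes $\phi_0$ into $(0,1)$. So we may take $\mathsf g=\mathsf g_\nu$ for some $\nu\in(\phi_0-1,\phi_0)$, and the identity to be $\mathsf g_0$. If $\nu=0$, then $I=I\circ\mathsf g$ by Lemma 4.5(1). Otherwise let $\nu_0<\nu_1$ be the two phases $0$ and $\nu$.

For a given $\alpha$, cut $[\nu_0,\nu_1]$ at the finitely many phases $\nu''$ with $r(\nu'')\le\max(k,C(\alpha))$, and apply Lemma 4.6 to each piece. By Lemma 4.4(2), the phases with $r(\nu'')>k$ contribute nothing. Hence
$$I(\mathsf g_{\nu_0}\alpha)-I(\mathsf g_{\nu_1}\alpha)=\sum_{\nu_0<\nu''\le\nu_1,\ r(\nu'')\le k}\big(I^\vee-I\big)(\mathsf g_{\nu''}\alpha).$$
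The index set of this finite sum depends only on $v$. Each summand is $\sim0$ by Lemma 4.4(2). This completes the proof of Proposition 1.5. ∎

## Appendix. List of symbols

| Symbol | Meaning |
|---|---|
| $D,\ W_i,\ E_i,\ f_i$ | abelian fiber, isotropic divisor classes, $E_8$ lattices, elliptic fibers |
| $k,\ T=(d_1,d_2,j)$ | degree over $\mathbb P^1$, Fourier exponent |
| $h^{(k)}$ | theta coefficients of $Z_k$ |
| $K(k),\ \rho$ | paramodular group and its representation |
| $\mathcal H$ | the highest polar surface |
| $\Lambda,\ (v,u,x)$ | Mukai lattice of the fiber, components of a class on $X$ |
| $\mathcal G_i$ | autoequivalences along $\pi_i$ |
| $I_i,\ I^{\mathcal T}$ | counts of $f_i$-stable sheaves and of $\mathcal T$-objects |
| $B_w,\ \sim$ | wall binomials, equality up to wall terms |
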